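\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,\mathrm d}
\newcommand{\ddx}{\frac{\mathrm d}{\mathrm dx}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jw}{\langle w\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Shock profiles of arbitrary strength for the Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

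\begin{abstract}
We prove that the Landau equation with hard potentials, $0<\gamma\le1$, has a smooth positive \emph{shock profile for every Mach number greater than one}. To our knowledge, shock profiles of the Landau and Boltzmann equations were previously known only for small amplitudes.

The proof rests on an \emph{unconditional estimate} for steady axisymmetric flows in a slab. Such a flow lies below a Gaussian that depends only on the inflow data and on the fluxes of mass, momentum and energy, provided that these fluxes are non-degenerate. No bound on the hydrodynamic fields is assumed, and the width of the slab plays no role.

This estimate makes the H\"older and Harnack theory of kinetic equations with rough coefficients available far from equilibrium. A degree argument and the relative entropy flux then produce the profile.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

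The regularity theory of the Kolmogorov equation with rough coefficients was developed in \cite{PP,WZ,GIMV,GI,GM} and placed on a geometric footing by Dietert, Mouhot, Niebel and Zacher \cite{DMNZ}. Much of its motivation comes from the Landau equation
\begin{equation}\label{eq:landau}
(\partial_t+v\cdot\nabla_x)f=Q(f,f),\qquad (t,x,v)\in\R\times\R^3\times\R^3 .
\end{equation}
With $z=v-w$ and $\Pi(z)=|z|^2\id-z\otimes z$, the collision operator is
\[
Q(h,f)(v)=\nabla_v\cdot\int_{\R^3}|z|^\gamma\,\Pi(z)\big(h(w)\nabla f(v)-f(v)\nabla h(w)\big)\dx w .
\]
Throughout, $\gamma\in(0,1]$, which is the range of \emph{hard potentials}.

The linear theory shows that solutions of \eqref{eq:landau} are smooth as long as the mass, energy and entropy densities stay under control \cite{GIMV,HS,Sn}. The obstacle to using it for large data is that this control has to be assumed. In this article we establish it for steady planar flows, and we use it to solve the shock structure problem at every amplitude.

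\subsection{Shock profiles}
Write $v=(v_1,v_\perp)\in\R\times\R^2$. From now on $x$ is a real variable, and we consider steady planar solutions
\begin{equation}\label{eq:steady}
v_1\partial_xf=Q(f,f)
\end{equation}
that are \emph{axisymmetric}, i.e.\ depend on $v$ only through $(v_1,|v_\perp|)$. The axisymmetric equilibria are the Maxwellians
\[
M_{\rho,u,T}(v)=\rho\,(2\pi T)^{-3/2}\exp\big(-|v-ue_1|^2/2T\big).
\]
Such a state is \emph{supersonic} if its Mach number $u/\sqrt{5T/3}$ exceeds one. The Rankine--Hugoniot conditions of a monatomic gas associate with a supersonic state $M_-=M_{\rho_-,u_-,T_-}$ the subsonic state $M_+=M_{\rho_+,u_+,T_+}$, where
\begin{equation}\label{eq:RH}
u_+=\frac{u_-^2+5T_-}{4u_-},\qquad \rho_+=\frac{\rho_-u_-}{u_+},\qquad T_+=u_+\Big(u_-+\frac{T_-}{u_-}-u_+\Big).
\end{equation}

\begin{theorem}\label{thm:shock}
Let $\gamma\in(0,1]$ and let $M_-$ be any supersonic Maxwellian. Then \eqref{eq:steady} has a positive axisymmetric solution $f\in C^\infty(\R\times\R^3)$ such that, for some $C,\beta>0$,
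\[
f(x,v)\le Ce^{-\beta|v|^2}\qquad\text{and}\qquad\lim_{x\to\pm\infty}\ \sup_{v\in\R^3}\,e^{\beta|v|^2/2}\,|f(x,v)-M_\pm(v)|=0 .
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By Galilean invariance, every entropic planar shock of the Euler equations for a monatomic gas is realised by a travelling wave of \eqref{eq:landau}.
\item The range of Mach numbers is optimal. By Proposition~\ref{prop:line}, no such profile with positive mass flux leaves a sonic or subsonic state.
\item We prove nothing about uniqueness, stability or the rate of convergence. The case $\gamma\le0$, which contains the Coulomb interaction, is not covered; see Remark~\ref{rem:soft}.
\end{enumerate}
\end{remark}

\subsection{An unconditional estimate for steady flows}
Along a solution of \eqref{eq:steady}, the \emph{fluxes}
\[
F(f)=(j,p,q)=\int_{\R^3}\big(v_1,\;v_1^2,\;v_1|v|^2\big)f\dx v
\]
do not depend on $x$. We call them \emph{admissible} if $j>0$, $p>0$ and $jq>p^2$. The last condition excludes a single cold beam. It holds for a supersonic Maxwellian, for which $jq-p^2=\rho^2T(3u^2-T)$.

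In a slab $[-L,L]$ we prescribe the incoming particles,
\begin{equation}\label{eq:inflow}
f(-L,v)=\phi_l(v)\ \text{ for }v_1>0,\qquad f(L,v)=\phi_r(v)\ \text{ for }v_1<0 ,
\end{equation}
and assume, for some $\Lambda_0\ge1$,
\begin{enumerate}
\item[\textbf{(H1)}] $0\le\phi\le\Lambda_0e^{-|v|^2/\Lambda_0}$ and $|\nabla\phi|\le\Lambda_0$ for $\phi=\phi_l,\phi_r$;
\item[\textbf{(H2)}] $\phi_l\ge1/\Lambda_0$ on the ball $B_1(2e_1)$.
\end{enumerate}

\begin{theorem}\label{thm:apriori}
Let $\gamma\in(0,1]$, let $\Lambda_0\ge1$, and let $K$ be a compact set of admissible fluxes. There are $C,\beta>0$, depending only on $\gamma$, $\Lambda_0$ and $K$, with the following property. If $L\ge1$ and $f\ge0$ is an axisymmetric weak solution of \eqref{eq:steady}, \eqref{eq:inflow} with \textbf{(H1)}, \textbf{(H2)} and $F(f)\in K$, then
\[
f(x,v)\le Ce^{-\beta|v|^2}\qquad\text{on }[-L,L]\times\R^3 .
\]
\end{theorem}

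Weak solutions are introduced in Definition~\ref{def:weak}. The decay required there is purely qualitative.

Let us explain the idea. The only coercive quantity at hand is $p=\int v_1^2f\dx v$, and it does not see particles near the plane $v_1=0$. Three configurations have to be excluded.
\begin{enumerate}
\item[\textbf{(C1)}] \emph{Fast particles moving almost parallel to the walls.} They can outnumber the slow ones and defeat the usual moment estimates. We give the velocity weight a sharp concave ridge along $v_1=0$. Diffusion pushes these particles off the ridge, and this outweighs what they gain from each other.
\item[\textbf{(C2)}] \emph{Collapse onto the axis $v_\perp=0$}, where the diffusion degenerates. For particles with $v_1>0$ the position acts as a time. We find two fluxes of such particles that increase with $x$ whenever they are small, so that they inherit lower bounds from the left wall.
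\item[\textbf{(C3)}] \emph{A cold dense component.} If it has density $\rho$ and thermal speed $r\ll1$, then $\rho r^2\lesssim p$. It therefore interacts with itself at a rate $\rho r^\gamma\lesssim r^{\gamma-2}$. Once \textbf{(C2)} is excluded, the rest of the gas disperses it at the larger rate $r^{-2}$.
\end{enumerate}

To pass to Theorem~\ref{thm:shock}, we inject $M_-$ at the left wall and raise the pressure at the right wall. By a degree argument, some pressure moves the state at $x=0$ to a prescribed small distance from $M_-$. The fluxes are then close to those of $M_-$, so Theorem~\ref{thm:apriori} applies and we can let $L\to\infty$. The entropy flux relative to $M_-$ is non-positive, and this forces the fluxes of the limit to be exactly those of $M_-$.

\subsection{Related literature}

\subsubsection{Kinetic shock profiles}
The kinetic theory of strong shocks goes back at least to the approximation of Mott-Smith \cite{MS}. Caflisch and Nicolaenko \cite{CN} constructed profiles of \emph{small} amplitude for the Boltzmann equation with cutoff; see also \cite{LY,MZ,PZ}. Small profiles were obtained without cutoff by Wynter \cite{Wy}, and for the Landau--Coulomb equation by Albritton, Bedrossian and Novack \cite{ABN}. The latter is the work closest to ours. All these results perturb a constant state or a Navier--Stokes profile.

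Large amplitudes have been reached for the Navier--Stokes equations \cite{Gi} and for simplified kinetic models, such as the Broadwell model \cite{Ca} and the scalar Perthame--Tadmor model \cite{Go}. We know of no earlier result at large amplitude for the Landau or Boltzmann collision operator.

\subsubsection{Large data}
The spatially homogeneous Landau equation is globally regular \cite{DV,GS}. For inhomogeneous large data and hard potentials, local existence \cite{ST} and conditional regularity \cite{Sn} are known, while singularities form for $\gamma\in(\sqrt3,2]$ \cite{BCG}. For the cutoff Boltzmann equation in one space dimension, pointwise bounds on finite time intervals were proved in \cite{BCP} for truncated kernels and recently by Zhu \cite{Zh2} for hard spheres. Steady $L^1$ solutions in a slab were constructed in \cite{AN}.

\subsubsection{Ideas taken from elsewhere}
Constructing a travelling wave by degree theory on a bounded interval, with a normalisation at the midpoint, is the method of Berestycki, Nicolaenko and Scheurer \cite{BNS}. Entropy flux inequalities at a wall, and their link with the Mach number, come from the theory of kinetic boundary layers \cite{CGS,BGH}. Our moment estimate starts from the computation in \cite{DV}, and Gaussian barriers are used as in \cite{CSS,Sn}. The linear results that we quote are collected in Theorem~\ref{thm:linear}.

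\subsection{Outline}
Section~\ref{sec:weak} introduces weak solutions and solves a linear problem in a slab. Sections~\ref{sec:mom}, \ref{sec:ell} and \ref{sec:int} exclude \textbf{(C1)}, \textbf{(C2)} and \textbf{(C3)} in turn, which proves Theorem~\ref{thm:apriori}. Theorem~\ref{thm:shock} is proved in Section~\ref{sec:shock}. Appendix~\ref{app:chain} justifies the integral identities, and Appendix~\ref{app:max} contains two computations with Maxwellians.

\subsection{Notation}
Gradients and unlabelled integrals are taken in the velocity variables. We write $z=v-w$, $f_*=f(w)$, $\rho=\int f$, $\jv=(1+|v|^2)^{1/2}$, and $A[\xi]=A\xi\cdot\xi$ for a matrix $A$. Note that $|z|\le\jv\jw$ and $\Pi(z)[\xi]=|z\times\xi|^2$. In Sections~\ref{sec:mom}--\ref{sec:int}, $f$ is a solution as in Theorem~\ref{thm:apriori}. There the constants $c,C>0$ depend only on $\gamma,\Lambda_0,K$ and on the order $k$ of the moment under study, unless a subscript indicates more. They never depend on $L$ or $x$.

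\section{Weak solutions and the linear problem}\label{sec:weak}

\subsection{Weak solutions}
Set
\[
A_h=\int|z|^\gamma\Pi(z)h_*\dx w,\qquad b_h=-2\int|z|^\gamma z\,h_*\dx w,\qquad c_h=2(3+\gamma)\int|z|^\gamma h_*\dx w .
\]
Then $\nabla\cdot A_h=b_h$ and $\nabla\cdot b_h=-c_h$, so that
\[
Q(h,f)=\nabla\cdot(A_h\nabla f-b_hf)=A_h:\nabla^2f+c_hf .
\]
The adjoint of $Q(h,\cdot)$ is
\[
\cL_h\varphi=\int|z|^\gamma(\ell_w\varphi)\,h_*\dx w,\qquad\text{where}\quad\ell_w\varphi=\Pi(z):\nabla^2\varphi-4z\cdot\nabla\varphi .
\]

\begin{definition}\label{def:weak}
Let $I$ be $[-L,L]$ or $\R$. Let $h\ge0$ be such that $\int\jv^3h$ is locally bounded on $I$, and let $S$ be bounded with bounded velocity support. A \emph{weak solution} of
\begin{equation}\label{eq:lin}
v_1\partial_xf=Q(h,f)+S
\end{equation}
is a continuous function on $I\times\R^3$ that solves \eqref{eq:lin} in the sense of distributions in the interior and satisfies $\jv^kf\in L^\infty(J\times\R^3)$ and $\jv^k\nabla f\in L^2(J\times\R^3)$ for all $k$ and all compact $J\subset I$. Equation \eqref{eq:steady} is the case $h=f$, $S=0$.
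\end{definition}

The next two lemmas are proved in Appendix~\ref{app:chain}.

\begin{lemma}\label{lem:chain}
Let $f$ be a weak solution of \eqref{eq:lin}, and let $\Psi\in C^2(\R)$ with $\Psi(0)=0$. Let $\varphi(x,v)$ be such that $\varphi$, $\partial_x\varphi$, $\nabla\varphi$ and $\nabla^2\varphi$ are bounded by a polynomial in $v$. Then $\int v_1\varphi\Psi(f)$ is absolutely continuous on compact subsets of $I$, and
\begin{align*}
\ddx\int v_1\varphi\Psi(f)&=\int\Psi(f)\,(v_1\partial_x\varphi+\cL_h\varphi)\\
&\quad+\int\varphi\Big(c_h\big(f\Psi'(f)-\Psi(f)\big)-\Psi''(f)A_h[\nabla f]+\Psi'(f)S\Big).
\end{align*}
\end{lemma}

Since $\int f\cL_f\varphi=0$ for $\varphi=1,v_1,|v|^2$, the fluxes of a weak solution of \eqref{eq:steady} are indeed constant. We denote the entropy dissipation and the entropy flux relative to $M_-$ by
\begin{align*}
D(f)&=2\iint|z|^\gamma\,\Pi(z)\big[(\nabla_v-\nabla_w)\sqrt{ff_*}\,\big],\\
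\cH(f)&=\int v_1\Big(f\log\frac f{M_-}-f+M_-\Big).
\end{align*}

\begin{lemma}\label{lem:entropy}
Let $\tau\in[0,1]$, and let $\chi(v)\ge0$ be bounded with bounded support. If $f\ge0$ is a weak solution of \eqref{eq:lin} with $h=(1-\tau)f+\tau M_-$ and $S=\tau\chi(M_--f)$, then
\[
-\ddx\cH(f)=(1-\tau)D(f)+\tau\int\Big(4M_-A_{M_-}\big[\nabla\sqrt{f/M_-}\,\big]+\chi\,(f-M_-)\log\frac f{M_-}\Big).
\]
\end{lemma}

Axisymmetry enters mainly through the following observation.

\begin{lemma}\label{lem:ring}
Let $h\ge0$ be axisymmetric and put $\lambda_h=\int|w_\perp|^{2+\gamma}h_*$. For all $v\in\R^3$ and $s>0$,
\[
A_h(v)\ge\tfrac13\lambda_h\,\id\qquad\text{and}\qquad\int|z_\perp|^sh_*\dx w\ge\frac12\int\big(|v_\perp|^2+|w_\perp|^2\big)^{s/2}h_*\dx w .
\]
\end{lemma}

\begin{proof}
For $|\xi|=1$ we have $|z|^\gamma\Pi(z)[\xi]\ge|z\times\xi|^{2+\gamma}$. When $w$ rotates about the axis, the mean of $|z\times\xi|^2$ is at least $|w_\perp|^2/2$. Jensen's inequality gives the first bound. The second holds because $v_\perp\cdot w_\perp\le0$ on half of each circle.
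\end{proof}

\subsection{Results from the linear theory}
A steady planar solution is in particular a solution in the variables $(t,x,v)\in\R^7$, so the kinetic De~Giorgi--Nash--Moser theory applies to it.

\begin{theorem}\label{thm:linear}
Let $I=[-L,L]$ with $L\ge1$, or $I=\R$, and let $R\ge1$. Let $A$ be symmetric, with $\Lambda^{-1}\id\le A\le\Lambda\id$ and $|B|\le\Lambda$ on $I\times B_{R+1}$. Let $f$ be a bounded solution of
\[
v_1\partial_xf=\nabla\cdot(A\nabla f)+B\cdot\nabla f+S\quad\text{in }I\times B_{R+1},
\]
with $\nabla f$ square integrable on bounded sets. If $I$ is bounded, assume that \eqref{eq:inflow} holds in the weak sense, with Lipschitz data.
\begin{enumerate}
\item (\cite{GIMV} in the interior, \cite{Si,Zh1} at the walls.) There are $\alpha,C>0$, depending only on $\Lambda$ and $R$, such that
\[
\|f\|_{C^\alpha(I\times B_R)}\le C\big(\|f\|_\infty+\|S\|_\infty+\|\phi_l\|_{C^{0,1}}+\|\phi_r\|_{C^{0,1}}\big).
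\]
\item (\cite{GI,DMNZ}.) If $f\ge0$ is continuous and $S\ge-Cf$, then in the interior of $I\times B_R$ the function $f$ is either positive or identically zero.
\end{enumerate}
\end{theorem}

Part (2) is the strong minimum principle. It follows from the weak Harnack inequality for $e^{Ct}f$ by chaining along kinetic trajectories, as in \cite{AEP}, since such trajectories join any two interior points $(x,v)$.

We write $h\in\cC(\Lambda)$ if $h\ge0$ and, for every $x$,
\[
\int h\ge\Lambda^{-1},\qquad\int\jv^3h\le\Lambda,\qquad A_h\ge\Lambda^{-1}\id .
\]
For such $h$, Theorem~\ref{thm:linear} applies to \eqref{eq:lin} for every $R$. By Lemma~\ref{lem:ring}, an axisymmetric $h$ with $0\le h\le C\jv^{-7}$ and $\int h\ge c$ belongs to $\cC(\Lambda)$ for some $\Lambda=\Lambda(\gamma,c,C)$.

\begin{lemma}\label{lem:rigid}
If $f\in\cC(\Lambda)$ is a weak solution of \eqref{eq:steady} and $\cH(f)$ is constant, then $f$ is a Maxwellian that does not depend on $x$.
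\end{lemma}

\begin{proof}
The solution is positive in the interior, and $D(f)=0$ for almost every $x$ by Lemma~\ref{lem:entropy}. By the equality case of the $H$-theorem, $f(x,\cdot)$ is a Maxwellian for these $x$. Hence $v_1\partial_xf=Q(f,f)=0$.
\end{proof}

\subsection{The linear problem in a slab}

\begin{prop}\label{prop:lin}
Given $\Lambda$ and $\Lambda_0$, there are $\beta,R_1,\Lambda_1>0$ such that the following holds with $\chi=\Lambda_1\mathbf 1_{B_{R_1}}(v)$. Let $L\ge1$, let $h\in\cC(\Lambda)$, let $g\ge0$ be bounded, and assume \textbf{(H1)}. Then
\begin{equation}\label{eq:damped}
v_1\partial_xf=Q(h,f)+\chi(g-f)
\end{equation}
has a unique weak solution satisfying \eqref{eq:inflow}. With $N=1+\sup_{[-L,L]\times B_{R_1}}g$, it obeys
\[
0\le f\le CNe^{-\beta|v|^2},\qquad\|f\|_{C^\alpha([-L,L]\times B_R)}\le C_RN,\qquad\|\jv^k\nabla f\|_{L^2(J\times\R^3)}\le C_kN
\]
for all $R$, $k$ and all intervals $J$ of length at most one. Here $\alpha=\alpha(R)$, and no constant depends on $L$.
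\end{prop}

\begin{proof}
Put $m=\jv^{10}$ and $G=e^{-\beta|v|^2}$. Direct computation gives
\begin{align*}
\cL_hm+c_hm&\le m\int|z|^\gamma\Big(-12+100\frac{\jw^2}{\jv^2}\Big)h_*,\\
Q(h,G)&\le G\int|z|^\gamma\big(-4\beta|z|^2+4\beta^2|v\times w|^2+8\big)h_* .
\end{align*}
A fixed amount of the mass of $h$ lies in a fixed ball, and $\int\jw^3h_*\le\Lambda$. We can therefore choose first $\beta\le1/\Lambda_0$ small, then $R_1$ and $\Lambda_1$ large, so that
\begin{equation}\label{eq:lyap}
\cL_hm+c_hm\le(2\chi-1)m,\qquad Q(h,G)\le(\chi-\mathbf 1_{B_{R_1}})G .
\end{equation}

\emph{Uniqueness.} For the difference $u$ of two solutions, Lemma~\ref{lem:chain} and \eqref{eq:lyap} give $\ddx\int v_1u^2m\le-\int u^2m$. Since $u$ vanishes on the inflow boundary $\Gamma_{\rm in}$, integration in $x$ shows that $u=0$.

\emph{Existence.} Let $\phi$ denote the inflow data. We look for $f_n\in H^1((-L,L)\times B_n)$, vanishing on $|v|=n$, such that for all $\varphi$ in the same space
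\begin{multline*}
\iint\Big(\tfrac1n\partial_xf_n\partial_x\varphi+v_1\partial_xf_n\,\varphi+(A_h\nabla f_n-b_hf_n)\cdot\nabla\varphi+\chi(f_n-g)\varphi\Big)\dx v\dx x\\
+\int_{\Gamma_{\rm in}}|v_1|(f_n-\phi)\varphi=0 .
\end{multline*}
With $\varphi=mf_n$, the transport and boundary parts of the bilinear form add up to $\frac12\int_{x=\pm L}|v_1|mf_n^2$. By \eqref{eq:lyap} the form is coercive, and the Lax--Milgram theorem provides $f_n$.

For $\kappa=CN$ with $C$ large, \eqref{eq:lyap} shows that $\kappa G$ is a supersolution of \eqref{eq:damped}, and $\kappa G\ge\phi$. Testing with $m(f_n-\kappa G)_+$ and with $m(f_n)_-$ gives $0\le f_n\le\kappa G$. Testing with $\jv^{2k}f_n$ then bounds $\jv^k\nabla f_n$ and $n^{-1/2}\partial_xf_n$ in $L^2$.

A weak limit $f$ solves \eqref{eq:damped} and satisfies \eqref{eq:inflow} weakly. Theorem~\ref{thm:linear} gives the H\"older bound, so $f$ is a weak solution in our sense. The gradient bound on $J$ follows from Lemma~\ref{lem:chain} with $\Psi(s)=s^2$ and $\varphi=\jv^{2k}$.
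\end{proof}

\section{Moment bounds from a weight with a ridge}\label{sec:mom}

The aim of this section is the following estimate.

\begin{prop}\label{prop:mom}
For every $k\ge0$ and every $x\in[-L,L]$,
\begin{equation}\label{eq:mom}
\int v_1^2\jv^kf\le C_k .
\end{equation}
\end{prop}

The positivity of the mass flux will be used through two lower bounds. With $R_0=2p/j$,
\begin{equation}\label{eq:bulk}
\rho\ge\int_{v_1>0}f\ge\frac{j^2}p,\qquad\int_{|v_1|\le R_0}f\ge\frac j{2R_0}.
\end{equation}
The first is the Cauchy--Schwarz inequality. The second follows from $j\le R_0\int_{|v_1|\le R_0}f+p/R_0$.

It suffices to treat large $k\ge4$. A particle of speed $|v|\gg1$ is slowed down over a distance $|v|^{1-\gamma}$, and the localisation in $x$ has to respect this length. For a parameter $y\ge0$ we therefore put
\[
\omega(v)=|v|^k\big(1+y\jv^{\gamma-1}\big)^{-2},\qquad\omega_0=(1+y)^{-2}.
\]
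As a function of $r=|v|$, and uniformly in $y$, this weight satisfies
\begin{enumerate}
\item[\textbf{(W1)}] $k\omega\le r\omega'\le(k+2)\omega$ and $r^2|\omega''|\le C\omega$;
\item[\textbf{(W2)}] $\omega\le|v|^k$ and $\omega\le\omega_0|v|^k\jv^2$;
\item[\textbf{(W3)}] $|v_1\partial_y\omega|\le2|v|^\gamma\omega$.
\end{enumerate}
With $\Theta=|w|^2/|v|^2$, we define at each $x$
\[
\cN=\iint|z|^\gamma\omega(v)ff_*,\qquad\cE=\iint|z|^\gamma\,\Theta\,\omega(v)ff_* .
\]

\begin{lemma}\label{lem:lower}
We have $\int\omega|v|^\gamma f\le C(\cN+\omega_0)$. Moreover, for every $\eps>0$,
\[
\int\omega|v|^{\gamma-2}f\le\eps\cN+C_\eps\omega_0 .
\]
\end{lemma}

\begin{proof}
Let $Z=\{|v_1|\le|v_\perp|\}$. Lemma~\ref{lem:ring} gives
\begin{equation}\label{eq:Z}
\rho\int_Z\omega|v|^\gamma f\le C\cN .
\end{equation}
If $v\notin Z$ and $|v|\ge4R_0$, then $\int|z|^\gamma f_*\ge c|v|^\gamma$ by \eqref{eq:bulk}. On $B_R\setminus Z$, both $\omega|v|^\gamma$ and $\omega|v|^{\gamma-2}$ are at most $C_R\omega_0v_1^2$ by \textbf{(W2)}. Since $\rho\ge c$, the first claim follows.

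In the second claim, the region $|v|\ge R$ contributes at most $CR^{-2}(\cN+\omega_0)$, and $B_R\setminus Z$ at most $C_R\omega_0$. On $B_R$ we have $\omega|v|^{\gamma-4}\le C_R\omega_0$. By the Cauchy--Schwarz inequality and \eqref{eq:Z}, the set $B_R\cap Z$ contributes at most $C_R\sqrt{\omega_0\cN}$. Choose $R$ large and use Young's inequality.
\end{proof}

We now add the ridge. Let $\sigma=v_1/|v|$ and, for $\theta\in(0,\frac12]$,
\[
\psi=\omega\,\Xi(\sigma),\qquad\Xi(\sigma)=3-\sqrt{\sigma^2+\theta^2}.
\]
Then $1\le\Xi\le3$, $|\Xi'|\le1$ and $\Xi''\le0$. On the cone $\mathcal G=\{|\sigma|\le\theta\}$ we have $\Xi''\le-1/(3\theta)$.

\begin{lemma}\label{lem:ridge}
For every sufficiently large $k$ there is $\theta$, independent of $y$, such that
\[
\int f\cL_f\psi\le-\cN-\cE+C\omega_0 .
\]
Moreover, $|\int f\cL_f(\sigma\omega)|\le C(\cN+\cE)$.
\end{lemma}

\begin{proof}
We compute
\[
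\ell_w|v|=2|v|(\Theta-1)-\frac{|v\times w|^2}{|v|^3},\qquad\Pi(z)\big[\nabla|v|\big]=\frac{|v\times w|^2}{|v|^2}\le|v|^2\Theta .
\]
By \textbf{(W1)}, it follows that $\ell_w\omega\le\omega(-2k+C\Theta)$ and $|\ell_w\omega|\le C\omega(1+\Theta)$. Since $|z|\le|v|(1+\sqrt\Theta)$ and $|\nabla\sigma|^2=(1-\sigma^2)/|v|^2$, we also have
\[
2|\Pi(z)\nabla\omega\cdot\nabla\sigma|\le2(k+2)\omega\sqrt\Theta\,(1+\sqrt\Theta)\le\omega(1+C\Theta),\qquad|\ell_w\sigma|\le C_0(1+\Theta),
\]
where $C_0$ does not depend on $k$. These bounds give the second claim. For the first, write
\[
\ell_w\psi=\Xi\,\ell_w\omega+2\Xi'\,\Pi(z)\nabla\omega\cdot\nabla\sigma+\omega\,\Xi'\ell_w\sigma+\omega\,\Xi''\,\Pi(z)[\nabla\sigma].
\]
Let $2k\ge C_0+3$. Applying Lemma~\ref{lem:ring} to the last term, we obtain
\begin{equation}\label{eq:ridge}
\int f\cL_f\psi\le-2\cN+C_1\cE-\frac{\mathcal K}{12\theta},\qquad\mathcal K=\lambda_f\int_{\mathcal G}\omega|v|^{-2}f,
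\end{equation}
with $C_1$ independent of $\theta$.

To estimate $\cE$, let $\eta\in(0,1)$ and distinguish four regions.
\begin{itemize}
\item If $|w|\le\eta|v|$, then $\Theta\le\eta^2$.
\item If $|v|\le\eta|w|$, then $\Theta\omega(v)\le\eta^{k-2}\omega(w)\le\eta^2\omega(w)$ by \textbf{(W1)}.
\item If $\eta|v|<|w|<|v|/\eta$ and $v,w\in\mathcal G$, then $|w|\le2|w_\perp|$, and
\[
|z|^\gamma\Theta\omega(v)\le C_\eta\,\omega(v)|v|^{-2}|w_\perp|^{2+\gamma}.
\]
\item If $\eta|v|<|w|<|v|/\eta$ and $w\notin\mathcal G$, then
\[
|z|^\gamma\Theta\omega(v)\le C_\eta\theta^{-2}\omega(v)|v|^{\gamma-2}w_1^2 .
\]
If instead $v\notin\mathcal G$, the same bound holds with $v$ and $w$ exchanged on the right.
\end{itemize}
Consequently
\[
\cE\le2\eta^2\cN+C_\eta\mathcal K+C_\eta\theta^{-2}p\int\omega|v|^{\gamma-2}f .
\]
Choose $\eta$ with $2\eta^2(C_1+1)\le\frac12$, and then $\theta$ with $(C_1+1)C_\eta\le1/(12\theta)$. Lemma~\ref{lem:lower} with $\eps$ small now gives
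\[
(C_1+1)\cE\le\cN+\frac{\mathcal K}{12\theta}+C\omega_0 .
\]
Together with \eqref{eq:ridge}, this is the first claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
Fix $x_0\in[-L,L]$ and take $y=\eps|x-x_0|$. By \textbf{(W3)}, $|v_1\partial_x\psi|\le6\eps|v|^\gamma\omega$. For a small fixed $\eps$, Lemmas~\ref{lem:chain}, \ref{lem:lower} and \ref{lem:ridge} yield
\[
\ddx\int v_1\psi f\le-\tfrac12(\cN+\cE)+C(1+\eps|x-x_0|)^{-2}.
\]
Integrate over $[-L,L]$. The incoming particles contribute at most $C$ by \textbf{(H1)}, and the outgoing ones have the favourable sign. Hence
\[
\int_{-L}^L(\cN+\cE)\dx x+\int|v_1|\,\omega f\Big|_{x=-L}\le C .
\]
The same lemmas give $|\ddx\int v_1\sigma\omega f|\le C(\cN+\cE+\omega_0)$. We integrate this from $-L$ to $x_0$, where $\omega=|v|^k$, and find $\int v_1^2|v|^{k-1}f(x_0,v)\dx v\le C$. Since $\int v_1^2f=p$ and $k$ is arbitrarily large, \eqref{eq:mom} follows.
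\end{proof}

\section{A lower bound for the diffusion matrix}\label{sec:ell}

Set $\mu=\int|v|^{2+\gamma}f$. At this stage we have no upper bound on $\mu$ or on $\rho$.

\begin{prop}\label{prop:ell}
For every $x\in[-L,L]$ we have $\mu\ge c$ and $A_f\ge c\mu\,\id$.
\end{prop}

We shall use an elementary fact twice. If an absolutely continuous function $E$ satisfies $E'\ge0$ almost everywhere on $\{E<c\}$, then $E\ge\min(c,E(-L))$ on $[-L,L]$.

\begin{lemma}\label{lem:forward}
There are $r_*\le1$ and $R_*\ge3$ such that $\int_{\{v_1\ge r_*\}\cap B_{R_*}}f\ge c$ for every $x$.
\end{lemma}

\begin{proof}
Let $E_1=\int(v_1)_+^3f$. Lemma~\ref{lem:chain} with $\varphi=(v_1)_+^2$ gives
\[
E_1'=\iint|z|^\gamma\big(2|z_\perp|^2\mathbf 1_{v_1>0}-8z_1(v_1)_+\big)ff_* .
\]
Put $\rho^+=\int_{v_1>0}f$ and $\lambda^+=\int_{v_1>0}|v_\perp|^{2+\gamma}f$. By Lemma~\ref{lem:ring}, the first term is at least $\rho\lambda^++\rho^+\lambda_f$.

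In the second term we use $|z_1v_1|\le\frac32(v_1^2+w_1^2)$, $|z|\le\jv\jw$ and \eqref{eq:mom}. They bound its absolute value by $C\int\jw^\gamma f_*$. We have $\jw^\gamma\le C_\eps+w_1^2+\eps|w_\perp|^{2+\gamma}$, and $\rho\ge\rho^+\ge c$ by \eqref{eq:bulk}. So this is at most $C_2\rho+\rho^+\lambda_f$, and therefore
\[
E_1'\ge\rho\,(\lambda^+-C_2).
\]
On the other hand, H\"older's inequality gives
\[
q\le E_1+\int(v_1)_+|v_\perp|^2f\le E_1+E_1^{1/5}(\lambda^+)^{3/5}\Big(\int v_1^2|v_\perp|^{4-3\gamma}f\Big)^{1/5}.
\]
Since $q\ge c$, this and \eqref{eq:mom} show that $\lambda^+>C_2$ whenever $E_1$ is small enough. By \textbf{(H2)}, $E_1(-L)\ge c$, and hence $E_1\ge c$ throughout the slab.

Finally, the region $0<v_1<r_*$ contributes at most $r_*p$ to $E_1$. The region $|v|\ge R_*$ contributes at most $C/R_*$, by \eqref{eq:mom}.
\end{proof}

Let $\zeta$ be a smooth function with $0\le\zeta\le1$ that equals one on $\{v_1\ge r_*\}\cap B_{R_*}$ and is supported in $\{v_1>r_*/2\}\cap B_{2R_*}$. Put $\bar\mu=\int\jv^{2+\gamma}f$. The next lemma is the only place where $jq>p^2$ is used, beyond the positivity of $q$.

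\begin{lemma}\label{lem:beam}
For every $x$ and every $v\in\operatorname{supp}\zeta$, we have $\int|z|^{2+\gamma}f_*\dx w\ge c\bar\mu$.
\end{lemma}

\begin{proof}
Call the integral $Y$. If $|w_1|\le r_*/4$ or $|w|\ge4R_*$, then $|z|\ge c\jw$. The remaining velocities contribute at most $Cp$ to $\bar\mu$. Thus $\bar\mu\le C(Y+1)$, and it suffices to prove $Y\ge c$.

Suppose not. Then there are axisymmetric $f_n(w)\ge0$, with fluxes in $K$ and satisfying \eqref{eq:mom} uniformly, and points $v_n\to\bar v$ in $\operatorname{supp}\zeta$, such that $Y_n\to0$. The masses are bounded above and below. Along a subsequence, $f_n$ converges to $\bar\rho\,\delta_{\bar v}$ with $\bar\rho>0$, together with its moments of order at most two. Axisymmetry forces $\bar v_\perp=0$. The energy flux converges too, because
\[
\int_{|w|\ge4R_*}|w_1||w|^2f_n\le\Big(\int w_1^2|w|^2f_n\Big)^{1/2}\Big(\int_{|w|\ge4R_*}|w|^2f_n\Big)^{1/2}\longrightarrow0 .
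\]
Hence $\bar\rho\,(\bar v_1,\bar v_1^2,\bar v_1^3)\in K$. These fluxes satisfy $jq=p^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ell}]
Let $\varphi=\zeta^4|v_\perp|^2$ and $E_2=\int v_1\varphi f$. The trace of $\Pi(z)$ over the two transverse directions is at least $|z|^2$. Hence
\[
|z|^\gamma\ell_w\varphi\ge2\zeta^4|z|^{2+\gamma}-C\zeta^2|v_\perp|\jw^{2+\gamma}.
\]
The mass of $f$ on $\operatorname{supp}\zeta$ is at most $Cp$, so $\int\zeta^2|v_\perp|f\le C\sqrt{E_2}$. Lemmas~\ref{lem:forward} and \ref{lem:beam} now give
\[
E_2'\ge\bar\mu\,\big(c-C\sqrt{E_2}\,\big).
\]
By \textbf{(H2)}, $E_2(-L)\ge c$, and hence $E_2\ge c$ throughout the slab. H\"older's inequality on $\operatorname{supp}\zeta$ yields $\lambda_f\ge c$. Then \eqref{eq:mom} gives $\lambda_f\le\mu\le C(\lambda_f+1)\le C\lambda_f$, and Lemma~\ref{lem:ring} concludes the proof.
\end{proof}

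\section{Gain of integrability and the pointwise bound}\label{sec:int}

For almost every $x$, the quantities
\[
\mathcal I=\int|\nabla f^2|^2,\qquad\cD=\int A_f[\nabla f^2]
\]
are finite. Proposition~\ref{prop:ell} gives $\cD\ge c\mu\mathcal I$. The inequalities of Sobolev and H\"older give
\begin{equation}\label{eq:sob}
\|f\|_{L^{12}}^4\le C\mathcal I,\qquad\int\jv f^4\le C\Big(\int\jv^2f\Big)^{8/11}\mathcal I^{9/11}.
\end{equation}

\begin{lemma}\label{lem:subcrit}
For every $\eps>0$ and almost every $x$,
\[
\int\big(c_f+\mu\jv\big)f^4\le\eps\cD+C_\eps .
\]
\end{lemma}

\begin{proof}
\emph{The term with $\mu$.} We estimate $\int\jv^3f$ by H\"older's inequality and \eqref{eq:sob} on the thin set $\{|v_1|\le\kappa\jv^{-6}\}$, and by \eqref{eq:mom} on its complement. For $\kappa\in(0,1)$ this gives
\[
\int\jv^3f\le C\kappa^{11/12}\mathcal I^{1/4}+C_\kappa .
\]
By \eqref{eq:sob} it follows that $\int\jv f^4\le\eps\mathcal I+C_\eps$. As $\mu\ge c$, it also follows that $\mu\le C(\mu\mathcal I)^{1/4}+C$. Thus $\mu\int\jv f^4\le2\eps\mu\mathcal I+C_\eps$, as required.

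\emph{The term with $c_f$.} Choose $r,a>0$ with $\mu=ar^{5+\gamma}$ and $\mathcal I=a^4r$, and put $\tilde f(v)=f(rv)/a$. Then
\[
\int|v|^{2+\gamma}\tilde f=\int|\nabla\tilde f^2|^2=1 .
\]
By \eqref{eq:sob}, applied to $\tilde f$, the quantities $\|\tilde f\|_{L^{12}}$, $\int\jv^2\tilde f$ and $\int\jv\tilde f^4$ are bounded by $C$. Scaling and $|z|\le\jv\jw$ give
\begin{equation}\label{eq:scale}
\int c_ff^4=\mu\mathcal I\int c_{\tilde f}\tilde f^4\le C\mu\mathcal I\int\jv\tilde f\le C\mu\mathcal I .
\end{equation}
It therefore suffices to show that $\int\jv\tilde f$ is small when $\mu\mathcal I$ is large.

Let $\vartheta=\int v_1^2\min(1,|v|^{1+\gamma})\tilde f$. Rescaling \eqref{eq:mom} with $k=0$ and $k=1+\gamma$, we find
\begin{equation}\label{eq:gain}
\vartheta\le\frac C\mu\min\big(r^\gamma,r^{-1}\big),\qquad\text{while}\qquad\mu\mathcal I=\mu^5r^{-19-4\gamma}.
\end{equation}
If $\mu\mathcal I$ is large, then $\mu$ is large or $r$ is small. Since $\mu\ge c$ and $\gamma>0$, the quantity $\vartheta$ is small in both cases.

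Finally, split the velocities into $\{|v|\ge1/\kappa\}$, the set $\{|v|<1/\kappa,\ |v_1|\le\kappa^4\}$ of volume at most $C\kappa^2$, and the rest. This gives
\[
\int\jv\tilde f\le C\kappa+C\kappa^{5/6}+C_\kappa\vartheta ,
\]
which completes the proof.
\end{proof}

\begin{remark}\label{rem:soft}
The factor $r^\gamma$ in \eqref{eq:gain} is the essential use of $\gamma>0$. For $\gamma\le0$, the bound on the momentum flux no longer makes the self-interaction of a cold component negligible.
\end{remark}

\begin{prop}\label{prop:hydro}
For every $x\in[-L,L]$ we have $\int\jv^3f\le C$.
\end{prop}

\begin{proof}
Fix $x_0$ and let $\xi(x)=e^{-|x-x_0|}$. Lemma~\ref{lem:chain} with $\Psi(s)=s^4$ reads
\[
\ddx\int v_1\varphi f^4=\int f^4\big(v_1\partial_x\varphi+\cL_f\varphi+3c_f\varphi\big)-3\int\varphi A_f[\nabla f^2].
\]
For $\varphi=\xi$, the right-hand side is at most $\xi\,(C-\cD)$ by Lemma~\ref{lem:subcrit}. Integrating and using \textbf{(H1)}, we obtain
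\[
\int_{-L}^L\xi\,\cD\dx x+\xi(-L)\int|v_1|f^4\Big|_{x=-L}\le C .
\]
Next take $\varphi=\xi v_1/\jv$. Distinguishing $|w|\le\jv$ from $|w|>\jv$, we see that
\[
\big|\cL_f(v_1/\jv)\big|\le C\int|z|^\gamma\Big(\frac{|z|^2}{\jv^2}+\frac{|z|}{\jv}\Big)f_*\le C(c_f+\mu).
\]
By Lemma~\ref{lem:subcrit}, $|\ddx\int v_1\varphi f^4|\le C\xi\,(1+\cD)$. Integration from $-L$ to $x_0$ gives
\[
\int v_1^2\jv^{-1}f^4\le C\qquad\text{at }x=x_0 .
\]
On $Z=\{|v_1|\le\jv^{-20}\}$, H\"older's inequality yields
\[
\int_Z\jv^3f\le\Big(\int v_1^2\jv^{-1}f^4\Big)^{1/4}\Big(\int_Z|v_1|^{-2/3}\jv^{13/3}\Big)^{3/4}\le C .
\]
Outside $Z$ we use \eqref{eq:mom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
By \eqref{eq:bulk} and Propositions~\ref{prop:ell} and \ref{prop:hydro}, $f\in\cC(\Lambda)$ with $\Lambda\le C$. Thus $f$ is the solution given by Proposition~\ref{prop:lin} for $h=g=f$. With $N=1+\max_{[-L,L]\times\overline B_{R_1}}f$, we obtain
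\[
f\le CNe^{-\beta|v|^2},\qquad\|f\|_{C^\alpha([-L,L]\times B_{R_1+1})}\le CN .
\]
Let the maximum be attained at $(x_0,v_0)$, and suppose $N\ge2$. The H\"older bound shows that $f(x_0,\cdot)\ge N/4$ on a ball of radius $c$ around $v_0$. Since $\rho(x_0)\le C$, we conclude that $N\le C$.
\end{proof}

\section{Construction of the shock profile}\label{sec:shock}

\subsection{Bounded solutions on the line}

\begin{prop}\label{prop:line}
Let $f$ be an axisymmetric weak solution of \eqref{eq:steady} on $\R$, with $0\le f\le Ce^{-\beta|v|^2}$ and $j>0$. Then one of the following holds.
\begin{enumerate}
\item $f$ is a Maxwellian that does not depend on $x$.
\item There are exactly two axisymmetric Maxwellians with fluxes $F(f)$. The solution converges to the supersonic one as $x\to-\infty$ and to the subsonic one as $x\to+\infty$, locally uniformly in $v$.
\end{enumerate}
\end{prop}

\begin{proof}
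Since $\rho\ge j^2/p$, we have $f\in\cC(\Lambda)$ for some $\Lambda$. Theorem~\ref{thm:linear} and Lemma~\ref{lem:chain} give H\"older and gradient bounds that are uniform in $x$. Hence every sequence of translates $f(x_n+\cdot)$ has a subsequence converging locally uniformly to a weak solution with the same Gaussian bound and the same fluxes.

By Lemma~\ref{lem:entropy}, $\cH(f)$ is non-increasing in $x$. It is bounded, so it has limits $\cH_l\ge\cH_r$ at $-\infty$ and $+\infty$. If they are equal, Lemma~\ref{lem:rigid} gives (1).

Otherwise, a limit of translates with $x_n\to-\infty$ has constant entropy flux $\cH_l$, and is a Maxwellian by Lemma~\ref{lem:rigid}. The same holds at $+\infty$ with the value $\cH_r$. Lemma~\ref{lem:RH} identifies these Maxwellians, independently of the subsequence, and gives (2).
\end{proof}

\subsection{The degree argument in a slab}
Let $\|\cdot\|$ denote the supremum norm with weight $\jv^7$, for functions of $v$ or of $(x,v)$. Fix a compact neighbourhood $K$ of $F(M_-)$ consisting of admissible fluxes, and let $\mathcal U$ be the neighbourhood of $M_-$ from Lemma~\ref{lem:min}. By Lemma~\ref{lem:RH}, we can fix $\delta>0$ such that every axisymmetric $g(v)$ with $\|g-M_-\|\le\delta$ has the following properties.
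\begin{enumerate}
\item[\textbf{(P1)}] $F(g)\in K$.
\item[\textbf{(P2)}] The supersonic Maxwellian with fluxes $F(g)$ exists and lies in $\mathcal U$.
\item[\textbf{(P3)}] If $g$ is a Maxwellian, then $g\in\mathcal U$.
\end{enumerate}

\begin{prop}\label{prop:slab}
There are $C,\beta>0$ such that, for every $L\ge1$, equation \eqref{eq:steady} has an axisymmetric weak solution $f_L$ on $[-L,L]$ with
\[
0\le f_L\le Ce^{-\beta|v|^2},\qquad\|f_L(0,\cdot)-M_-\|=\delta,\qquad\cH(f_L)\le0 .
\]
\end{prop}

\begin{proof}
\emph{The setting.} We take $\phi_l=M_-$ and $\phi_r=(1+s)M_-$ with $s\in[0,s_1]$, where $s_1\ge0$ is so large that
\begin{equation}\label{eq:s1}
(1+s_1)\int_{v_1<0}v_1^2M_->\max_Kp .
\end{equation}
These data satisfy \textbf{(H1)} and \textbf{(H2)} for some $\Lambda_0$. Let $C,\beta$ be given by Theorem~\ref{thm:apriori}. Fix $R>\max(\|Ce^{-\beta|v|^2}\|,\|M_-\|)$ and put $\rho_0=\frac12\min_Kj^2/p$.

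Let $X$ be the Banach space of continuous axisymmetric functions on $[-L,L]\times\R^3$ with finite norm $\|\cdot\|$. The set
\[
\cO=\Big\{g\in X:\ \|g\|<R,\ \ \|g(0,\cdot)-M_-\|<\delta,\ \ \min_x\int g_+>\rho_0\Big\}
\]
is open and bounded, and it contains $M_-$.

For $g\in\overline\cO$ and $\tau\in[0,1]$, the function $h=(1-\tau)g_++\tau M_-$ lies in $\cC(\Lambda)$ for a fixed $\Lambda$. Let $\mathcal T_{s,\tau}(g)$ be the solution of
\[
v_1\partial_xf=Q(h,f)+\chi(h-f)
\]
with inflow data \eqref{eq:inflow}, given by Proposition~\ref{prop:lin}. It is axisymmetric by uniqueness. The Gaussian and H\"older bounds confine these solutions to a compact subset of $X$. Together with the gradient bound and uniqueness, this shows that $\mathcal T_{s,\tau}(g)$ is continuous in $(s,\tau,g)$. Fixed points are non-negative, and for $\tau=0$ they solve \eqref{eq:steady}.

\emph{The degree for $s=0$.} Let $f$ be a fixed point of $\mathcal T_{0,\tau}$. The function $f\log(f/M_-)-f+M_-$ is non-negative and vanishes for incoming velocities at both walls. Hence $\cH(f)\le0$ at $x=-L$ and $\cH(f)\ge0$ at $x=L$. By Lemma~\ref{lem:entropy}, $\cH(f)$ is constant and the dissipation vanishes.

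If $\tau>0$, it follows that $f/M_-$ does not depend on $v$ and equals one on $B_{R_1}$. If $\tau=0$, then $f$ does not depend on $x$ by Lemma~\ref{lem:rigid}, so it agrees with the inflow data. In both cases $f=M_-$. As $\mathcal T_{0,1}$ is the constant map $M_-$, homotopy invariance of the Leray--Schauder degree \cite{De} gives
\[
\deg(\id-\mathcal T_{0,0},\cO,0)=1 .
\]

\emph{Raising the pressure.} A fixed point of $\mathcal T_{s,0}$ in $\overline\cO$ has fluxes in $K$, by \textbf{(P1)}. For $s=s_1$ there is none, since $p=\int v_1^2f(L,v)\dx v$ would contradict \eqref{eq:s1}. So the degree cannot be defined and constant on all of $[0,s_1]$, and for some $s$ the map $\mathcal T_{s,0}$ has a fixed point $f_L\in\partial\cO$.

Theorem~\ref{thm:apriori} gives $f_L\le Ce^{-\beta|v|^2}$, so $\|f_L\|<R$. Also $\int f_L\ge j^2/p>\rho_0$ at every $x$. The only remaining way to lie on $\partial\cO$ is $\|f_L(0,\cdot)-M_-\|=\delta$. Finally, $\cH(f_L)$ is non-increasing, and it is non-positive at the left wall.
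\end{proof}

\subsection{The limit of infinite width}

\begin{proof}[Proof of Theorem~\ref{thm:shock}]
The solutions $f_L$ lie in a fixed class $\cC(\Lambda)$, so they satisfy the bounds of Proposition~\ref{prop:lin} uniformly in $L$. Along a sequence $L\to\infty$ they converge locally uniformly to an axisymmetric weak solution $f$ of \eqref{eq:steady} on $\R$. By the Gaussian bound,
\[
0\le f\le Ce^{-\beta|v|^2},\qquad\|f(0,\cdot)-M_-\|=\delta,\qquad\cH(f)\le0 ,
\]
and $j>0$ by \textbf{(P1)}. We apply Proposition~\ref{prop:line}.

If $f$ were a constant Maxwellian, it would lie in $\mathcal U$ by \textbf{(P3)}. Lemma~\ref{lem:min} would then give $f=M_-$, which is impossible because $\delta>0$.

Therefore, as $x\to-\infty$, $f$ converges to the supersonic Maxwellian $M$ with fluxes $F(f)$. We have $M\in\mathcal U$ by \textbf{(P2)}, and $\cH(M)\le0$. Lemma~\ref{lem:min} gives $M=M_-$. Hence $F(f)=F(M_-)$, and the limit at $+\infty$ is $M_+$ by Lemma~\ref{lem:RH}. The Gaussian bound upgrades the convergence to the stated norm.

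The profile is positive by Theorem~\ref{thm:linear}(2). Finally, a weak solution of \eqref{eq:landau} with hard potentials that lies below a fixed Gaussian and has mass density bounded below is of class $C^\infty$. This is contained in the conditional regularity theorem of Snelson \cite{Sn}, which builds on \cite{GIMV,HS}.
\end{proof}

\appendix

\section{Justification of the integral identities}\label{app:chain}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Mollification in $x$ commutes with $v_1\partial_x$ and with $\nabla$. The mollified function $f^\eps$ therefore satisfies
\[
v_1\partial_xf^\eps=\nabla\cdot(A_h\nabla f-b_hf)^\eps+S^\eps .
\]
Test this with $\Psi'(f^\eps)\varphi$, multiplied by a compactly supported test function of $x$. The coefficients grow polynomially, and $f^\eps$, $\nabla f^\eps$ converge in every polynomially weighted $L^2$ space. Letting $\eps\to0$ gives, in the sense of distributions,
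\[
\ddx\int v_1\varphi\Psi(f)=\int\Psi(f)v_1\partial_x\varphi-\int(A_h\nabla f-b_hf)\cdot\nabla\big(\Psi'(f)\varphi\big)+\int\Psi'(f)\varphi S .
\]
Use $f\Psi''(f)\nabla f=\nabla(f\Psi'(f)-\Psi(f))$ and integrate by parts in $v$ to obtain the stated formula. Its right-hand side is integrable on compact subsets of $I$, and $\int v_1\varphi\Psi(f)$ is continuous up to the walls. The identity thus holds up to the walls.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Apply Lemma~\ref{lem:chain} with $\varphi=1$ and $\Psi(s)=\int_0^s\log(r+\eps)\dx r$ for $s\ge0$. The terms $A_h[\nabla f]/(f+\eps)$ and $-\tau\chi M_-\log(f+\eps)$ increase as $\eps\downarrow0$, and they enter with the same sign. All other terms are dominated. In the limit,
\[
\ddx\int v_1(f\log f-f)=\int\big(c_hf-4A_h[\nabla\sqrt f\,]+S\log f\big).
\]
Subtract the identity for $\Psi(s)=s$ and $\varphi=\log M_-$. The collision terms are linear in $h$. For $h=f$ they equal $-D(f)$, because $\log M_-$ is a collision invariant. For $h=M_-$ they equal $-4\int M_-A_{M_-}[\nabla\sqrt{f/M_-}\,]$, because $b_{M_-}=A_{M_-}\nabla\log M_-$.
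\end{proof}

\section{Two classical facts about Maxwellians}\label{app:max}

\begin{lemma}\label{lem:RH}
At most two axisymmetric Maxwellians have given fluxes $(j,p,q)$ with $j>0$. If there are two, then one is supersonic, the other is subsonic, and the supersonic one has the larger value of $\cH$. For the fluxes $F(M_-)$ they are $M_-$ and $M_+$. For nearby fluxes both exist, and they depend continuously on the fluxes.
\end{lemma}

\begin{proof}
The relations $\rho u=j$, $\rho(u^2+T)=p$ and $\rho u(u^2+5T)=q$ are equivalent to
\[
\rho=j/u,\qquad T=u\,(p/j-u),\qquad4ju^2-5pu+q=0 .
\]
Write the roots as $u_*(1\pm y)$, where $u_*=5p/(8j)$. A state is supersonic exactly when $u>u_*$. If both roots give distinct Maxwellians, then $0<y<3/5$. For $F(M_-)$ the roots are simple and give \eqref{eq:RH}, which proves the last two claims.

Up to a term that depends only on the fluxes, $\cH$ equals $j\log(\rho T^{-3/2})$, and hence $-\frac j2\log\big(u^5(p/j-u)^3\big)$. Its value at the larger root exceeds its value at the smaller root by
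\[
j\,\big(3\operatorname{artanh}(5y/3)-5\operatorname{artanh}y\big).
\]
This is positive, since $\operatorname{artanh}$ is strictly convex on $[0,1)$ and vanishes at zero.
\end{proof}

\begin{lemma}\label{lem:min}
If $M_-$ is supersonic, it has a neighbourhood $\mathcal U$ in the family of axisymmetric Maxwellians such that $\cH(M)>0$ for all $M\in\mathcal U\setminus\{M_-\}$.
\end{lemma}

\begin{proof}
Put $\xi=(v-u_-e_1)/\sqrt{T_-}$, and write $M=M_-e^\psi$ with $\psi=a+b\xi_1+d(|\xi|^2-3)$. Then
\[
\cH(M)=\tfrac12\int v_1\psi^2M_-+O\big(|(a,b,d)|^3\big).
\]
Evaluating the Gaussian moments and using the Cauchy--Schwarz inequality,
\begin{align*}
\int v_1\psi^2M_-&=\rho_-\Big(u_-(a^2+b^2+6d^2)+2\sqrt{T_-}\,b\,(a+2d)\Big)\\
&\ge\rho_-\Big(u_--\sqrt{5T_-/3}\,\Big)(a^2+b^2+6d^2).\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABN} D.~Albritton, J.~Bedrossian and M.~Novack, Kinetic shock profiles for the Landau equation, arXiv:2402.01581.
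\bibitem{AEP} F.~Anceschi, M.~Eleuteri and S.~Polidoro, A geometric statement of the Harnack inequality for a degenerate Kolmogorov equation with rough coefficients, \emph{Commun. Contemp. Math.} 21 (2019).
\bibitem{AN} L.~Arkeryd and A.~Nouri, $L^1$ solutions to the stationary Boltzmann equation in a slab, \emph{Ann. Fac. Sci. Toulouse Math.} 9 (2000).
\bibitem{BCG} J.~Bedrossian, J.~Chen, M.~P.~Gualdani, S.~Ji, V.~Vicol and J.~Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{BNS} H.~Berestycki, B.~Nicolaenko and B.~Scheurer, Traveling wave solutions to combustion models and their singular limits, \emph{SIAM J. Math. Anal.} 16 (1985).
\bibitem{BCP} A.~Biryuk, W.~Craig and V.~Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, \emph{C. R. Math. Acad. Sci. Paris} 342 (2006).
\bibitem{BGH} A.~V.~Bobylev, R.~Grzhibovskis and A.~Heintz, Entropy inequalities for evaporation/condensation problem in rarefied gas dynamics, \emph{J. Stat. Phys.} 102 (2001).
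\bibitem{Ca} R.~E.~Caflisch, Navier--Stokes and Boltzmann shock profiles for a model of gas dynamics, \emph{Comm. Pure Appl. Math.} 32 (1979).
\bibitem{CN} R.~E.~Caflisch and B.~Nicolaenko, Shock profile solutions of the Boltzmann equation, \emph{Comm. Math. Phys.} 86 (1982).
\bibitem{CSS} S.~Cameron, L.~Silvestre and S.~Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
\bibitem{CGS} F.~Coron, F.~Golse and C.~Sulem, A classification of well-posed kinetic layer problems, \emph{Comm. Pure Appl. Math.} 41 (1988).
\bibitem{De} K.~Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.
\bibitem{DV} L.~Desvillettes and C.~Villani, On the spatially homogeneous Landau equation for hard potentials, Part I, \emph{Comm. Partial Differential Equations} 25 (2000).
\bibitem{DMNZ} H.~Dietert, C.~Mouhot, L.~Niebel and R.~Zacher, Critical trajectories in kinetic geometry, arXiv preprint, 2025.
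\bibitem{Gi} D.~Gilbarg, The existence and limit behavior of the one-dimensional shock layer, \emph{Amer. J. Math.} 73 (1951).
\bibitem{Go} F.~Golse, Shock profiles for the Perthame--Tadmor kinetic model, \emph{Comm. Partial Differential Equations} 23 (1998).
\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19 (2019).
\bibitem{GI} J.~Guerand and C.~Imbert, Log-transform and the weak Harnack inequality for kinetic Fokker--Planck equations, \emph{J. Inst. Math. Jussieu} 22 (2023).
\bibitem{GM} J.~Guerand and C.~Mouhot, Quantitative De Giorgi methods in kinetic theory, \emph{J. \'Ec. polytech. Math.} 9 (2022).
\bibitem{GS} N.~Guillen and L.~Silvestre, The Landau equation does not blow up, \emph{Acta Math.} 234 (2025).
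\bibitem{HS} C.~Henderson and S.~Snelson, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation, \emph{Arch. Ration. Mech. Anal.} 236 (2020).
\bibitem{LY} T.-P.~Liu and S.-H.~Yu, Boltzmann equation: micro-macro decompositions and positivity of shock profiles, \emph{Comm. Math. Phys.} 246 (2004).
\bibitem{MZ} G.~M\'etivier and K.~Zumbrun, Existence and sharp localization in velocity of small-amplitude Boltzmann shocks, \emph{Kinet. Relat. Models} 2 (2009).
\bibitem{MS} H.~M.~Mott-Smith, The solution of the Boltzmann equation for a shock wave, \emph{Phys. Rev.} 82 (1951).
\bibitem{PP} A.~Pascucci and S.~Polidoro, The Moser's iterative method for a class of ultraparabolic equations, \emph{Commun. Contemp. Math.} 6 (2004).
\bibitem{PZ} A.~Pogan and K.~Zumbrun, Center manifolds for a class of degenerate evolution equations and existence of small-amplitude kinetic shocks, \emph{J. Differential Equations} 264 (2018).
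\bibitem{Si} L.~Silvestre, H\"older estimates for kinetic Fokker--Planck equations up to the boundary, \emph{Ars Inven. Anal.} (2022).
\bibitem{Sn} S.~Snelson, Gaussian bounds for the inhomogeneous Landau equation with hard potentials, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{ST} S.~Snelson and S.~A.~Taylor, Existence of smooth solutions to the Landau equation with hard potentials and irregular initial data, arXiv:2407.10293.
\bibitem{WZ} W.~Wang and L.~Zhang, The $C^\alpha$ regularity of weak solutions of ultraparabolic equations, \emph{Discrete Contin. Dyn. Syst.} 29 (2011).
\bibitem{Wy} D.~Wynter, Shock profiles for the long-range Boltzmann equation, arXiv preprint, 2024.
\bibitem{Zh1} Y.~Zhu, Regularity of kinetic Fokker--Planck equations in bounded domains, \emph{Ann. H. Lebesgue} 7 (2024).
\bibitem{Zh2} Y.~Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.
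\end{thebibliography}

\end{document}
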